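\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\title{{\bf Categorification of small quantum groups\\ of simply-laced Kac--Moody type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\PP{\mathbb P}
\def\Op{\mathbb O_p}
\def\ot{\otimes}
\def\lra{\longrightarrow}
\def\mc{\mathcal}
\def\T{\mathcal T}
\def\OO{\mathcal O}
\def\f{\mathbf f}
\def\Hom{\mathrm{Hom}}
\def\HOM{\mathrm{HOM}}
\def\Res{\mathrm{Res}}
\def\Sym{\mathrm{Sym}}
\newcommand{\w}[1]{\langle #1\rangle}

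\begin{document}
\maketitle

\begin{abstract}
We compute the Grothendieck ring of the $p$-DG Khovanov--Lauda--Rouquier
algebras of an arbitrary simply-laced Kac--Moody Cartan datum, over any field of
characteristic $p$. It is the positive half of the small quantum group at a prime
root of unity, as conjectured by Khovanov and Qi. Adding divided powers yields
Lusztig's integral form. The main step is the construction of a bounded
$t$-structure on a category of $p$-DG modules.
\end{abstract}

\tableofcontents

\section{Introduction}

Quantum invariants of three-manifolds are built from quantum groups whose
parameter is a root of unity. In 1994, Crane and Frenkel \cite{CF} proposed to
reach dimension four by lifting these quantum groups to categories. Khovanov
\cite{Kh} found a way to lift the ground ring. Over a field $\Bbbk$ of
characteristic $p$, the stable category of finite dimensional graded modules
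over $\Bbbk[\partial]/(\partial^p)$, with $\deg\partial=2$, has Grothendieck ring
\[
\Op=\Z[q]/(1+q^2+\cdots+q^{2p-2}).
\]
Qi \cite{Q1} then attached to any $p$-DG algebra $A$ a compact derived category
$\mc D^c(A,\partial)$, whose Grothendieck group $K_0(A,\partial)$ is an
$\Op$-module. It remained to find $p$-DG algebras for which this group is a
quantum group.

For generic $q$, the positive half of the quantum group of a graph $\Gamma$ is
categorified by the KLR algebras $R(\nu)$ \cite{KL1,KL2,Rou}. Khovanov and Qi
\cite{KQ} singled out two conjugate $p$-differentials $\partial_{\pm1}$ on these
algebras. They conjectured that the result categorifies the positive half of the
small quantum group of $\Gamma$ \cite[Conjecture 4.18]{KQ}, and they proved this for
$\mathfrak{sl}_2$. Elias and Qi \cite{EQ1,EQ2} went on to the whole of quantum
$\mathfrak{sl}_2$ and its divided powers, and Stephens \cite{St} treated the
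positive half of $\mathfrak{sl}_3$. These arguments need an explicit
decomposition of every projective module, compatible with the differential. As
explained in \cite[Section 1.3]{EQ3}, such decompositions are out of reach in
higher rank. Another method, due to Qi and Sussan \cite{QS}, stratifies the
derived category of a quasi-hereditary $p$-DG algebra. KLR algebras have a
stratification of this kind when $\Gamma$ is a Dynkin diagram \cite{BKM}, but our
concern is with all graphs, including those of affine and indefinite type.

The central difficulty is that $\mc D^c(A,\partial)$ is closed under direct
summands, and summands can create unexpected classes. Qi \cite{Q3} has recently
shown that this happens even for $\Bbbk[x,y]/(x^2,y^2)$ with zero differential,
where $K_0$ acquires $p$-torsion. In the same paper he excludes such classes, by
means of a simple-minded collection, for nonnegatively graded algebras having a
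large gap above degree zero. KLR algebras have elements of negative degree and no
such gap.

In this paper we prove that, for every graph $\Gamma$ without loops or multiple
edges and every field of characteristic $p>0$, there is an isomorphism of
$\Op$-algebras
\[
\bigoplus_\nu K_0(R(\nu),\partial_{\pm1})\;\cong\;u^+_{\Op}(\Gamma)
\]
(Theorem \ref{thm-main}). Here $u^+_{\Op}(\Gamma)$ is the subalgebra generated by
the Chevalley generators in Lusztig's integral form over $\Op$. The same theorem
categorifies Lusztig's form itself. It follows that every compact $p$-DG module
is quasi-isomorphic to a finite cell module (Corollary \ref{cor-cell}).

The proof does not decompose any projective module. Instead we construct a
bounded $t$-structure (Theorem \ref{thm-t}). For each vertex $i$, we glue one on
the subcategory generated by monomials that begin with $i$. We then show that the
simple objects obtained from two vertices are either isomorphic or orthogonal.
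This condition involves only two vertices at a time, and two vertices span a
diagram of type $A_2$ or $A_1\times A_1$. To check it we need a vanishing theorem
for negatively twisted restriction functors, which is proved in the same
induction. The gluing follows \cite{BBD}. The reduction to two vertices and the
simultaneous induction are modeled on the constructions of canonical bases by
Lusztig \cite{Lu1} and Kashiwara \cite{Kas}.

Section 2 collects facts on $p$-complexes, symmetric polynomials and
simple-minded sets. Section 3 sets up the module categories and their
restriction functors. The $t$-structure is built in Section 4, and Grothendieck
groups are computed in Section 5.

Two points about scope should be noted. Outside finite type there are
inequivalent candidates for the name ``small quantum group'', and the theorem
determines which one is categorified (Remark \ref{rmk-form}). Also, we treat the
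multiplication only, and do not construct a functor lifting the comultiplication.

\section{Balanced $p$-complexes}

All the $p$-complexes that we shall meet lie in a semisimple part of the stable
category. This section describes that part and the main examples. Throughout,
$\Bbbk$ is a field of characteristic $p>0$, modules are graded, $\deg\partial=2$,
and $\{1\}$ raises degrees by one.

\subsection{The base category}

We write $\simeq$ for isomorphism in the stable category of $p$-complexes. Let
$V_l$ be the indecomposable $p$-complex of dimension $l+1$ placed in degrees
$-l,-l+2,\dots,l$. Thus $V_{p-1}\simeq0$, and unless stated otherwise the index of
$V_l$ lies in $\{0,\dots,p-2\}$. By \cite[Section 2.1]{KQ}, we have
$V_l[-1]\simeq V_{p-2-l}\{p\}$. Moreover $V_k\ot V_l$ is stably a sum of unshifted
$V_m$'s, in which $V_0$ has multiplicity $\delta_{kl}$. A stable map from $\Bbbk$
to $V_m\{d\}$ can be nonzero only if $m+d=0$. Hence
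\begin{equation}\label{eq-V}
\Hom(V_k,V_l[n])=\Bbbk^{\delta_{kl}\delta_{n0}},\qquad \Hom(V_k,V_l[n]\{1\})=0 .
\end{equation}

\begin{defn}
A $p$-complex $W$ is \emph{balanced} if it is stably a direct sum of complexes
$V_l\{pn\}$ with $n\in\Z$. We write $W\geq d$ if, in addition, only $n\geq d$ occur.
\end{defn}

By \eqref{eq-V}, balanced complexes are closed under shifts $[\pm1]$, cones,
direct sums and summands. If $W\ge d$ and $W'\ge d'$, then $W\ot W'\ge d+d'$. If
$W\not\simeq0$ is balanced and finite dimensional, then $\Bbbk$ is a summand of
$W^*\ot W$.

\begin{lemma}\label{lemma-z}
Let $W$ be a $p$-complex of countable dimension, concentrated in degrees
$\geq d$. Suppose that $W$ has an operator $z$ of degree $-2$ such that
$[\partial,z]$ multiplies each homogeneous vector by its degree. Then $W$ is
balanced and $W\ge d/p$.
\end{lemma}

\begin{proof}
For homogeneous $v$, the vectors $\partial^az^bv$ span a finite dimensional
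subspace stable under $\partial$ and $z$. So $W$ is built by cones and direct sums
from simple $(\partial,z)$-modules. A simple module has a basis
$v,\partial v,\dots,\partial^{s-1}v$ with $zv=0$ and $\partial^sv=0$. If $s=p$, it is
contractible. Otherwise $0=z\partial^sv=-s(\deg v+s-1)\partial^{s-1}v$, so its
middle degree is divisible by $p$. The bound is then clear.
\end{proof}

\subsection{Symmetric polynomials}

Let $\Sym_m\subset\Bbbk[x_1,\dots,x_m]$ be the ring of symmetric polynomials, with
$\deg x_k=2$, $\partial x_k=x_k^2$ and $zx_k=-1$. Let $e_k$ be the elementary
symmetric polynomials. Elias and Qi proved that the inclusion
\begin{equation}\label{eq-sym}
Z_m:=\Bbbk[e_p^p,e_{2p}^p,\dots,e_{\lfloor m/p\rfloor p}^p]\lra \Sym_m
\end{equation}
is a quasi-isomorphism (\cite[Proposition 2.16]{EQ2}, see also \cite[Section 2.2]{Q2}).

For $c\in\Z$, let $\OO_m(c)=\Sym_m\cdot v$, where $\deg v=-mc$,
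$\partial v=-ce_1v$ and $zv=0$. Put $\OO_m=\OO_m(0)$. Then
\begin{equation}\label{eq-O}
\OO_m(c-p)=\OO_m(c)\{pm\},\qquad \OO_1(-1)\simeq0,\qquad \OO_m(c)\ge -mc/p .
\end{equation}
Also, $\Sym_m$ is the direct sum of $\Bbbk$ and a complex which is $\geq1$.

To explain the notation, regard $\PP^m$ as the space of effective divisors of
degree $m$ on $\PP^1$. Taking sections over $\mathbb A^m=\mathrm{Spec}\,\Sym_m$ is an
exact functor from $SL_2$-equivariant coherent sheaves to $p$-DG $\Sym_m$-modules
with an operator $z$ as in Lemma \ref{lemma-z}. It takes $\OO(c)$ to $\OO_m(c)$.
Pushing forward along the addition map $\PP^a\times\PP^b\to\PP^{a+b}$ corresponds to
restricting scalars.

Let $W_{a,b}=H^0(\PP^a,\OO(b))\subset\OO_a(b)$. It consists of the symmetric
polynomials of degree at most $b$ in each variable. It is balanced, and its graded
dimension is the quantum binomial coefficient ${a+b\brack a}$. Its Schur basis is a
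basis of $\Sym_a\ot\Sym_b$ over $\Sym_{a+b}$, so
\begin{equation}\label{eq-W}
\OO_a(b)\ot\OO_b\cong W_{a,b}\ot\OO_{a+b}
\end{equation}
as $p$-DG $\Sym_{a+b}$-modules. Set $W^!_b=W_{0,1}\ot W_{1,1}\ot\cdots\ot W_{b-1,1}$.

\begin{lemma}\label{lemma-W}
\begin{enumerate}
\item[(i)] If $b<p$, then $W^!_b$ is stably a nonzero sum of $V_l$'s, and $W_{a,b}\geq0$.
\item[(ii)] If $p\mid b$, then $W_{a,b}\not\simeq0$.
\item[(iii)] If $p\mid a+b$ and $p\nmid a$, then $W_{a,b}\simeq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $W_{a,1}$ we have $\partial(e_kv)=-(k+1)e_{k+1}v$. Thus $W_{a,1}\simeq V_s\{a-s\}\geq0$,
where $s\in\{0,\dots,p-1\}$ is the residue of $a$. For $b<p$ this gives
$W^!_b=V_0\ot\cdots\ot V_{b-1}$, which has dimension prime to $p$. Now apply
\eqref{eq-W} in two orders to $\OO_a(b)\ot\OO_1(b-1)\ot\cdots\ot\OO_1(0)$, and reduce
modulo the augmentation ideal of $\Sym_{a+b}$. We get
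$W_{a,b}\ot W^!_b\cong W_{a,1}\ot\cdots\ot W_{a+b-1,1}\geq0$, and (i) follows.

In (ii), the value of ${a+b\brack a}$ at a primitive $2p$-th root of unity is
$\pm\binom{\lfloor (a+b)/p\rfloor}{b/p}\neq0$.

For (iii), multiplication by the Vandermonde determinant identifies $\OO_a(b)$ with
$\Lambda^aU$, where $U=\OO_1(a+b-1)\simeq0$. As $p\nmid a$, this is a summand of
$U\ot\Lambda^{a-1}U\simeq0$. Now use \eqref{eq-W}.
\end{proof}

\subsection{Simple-minded sets}

Let $\T$ be a $\Bbbk$-linear triangulated category with direct sums. If a
localizing subcategory $\T'$ is generated by compact objects, there are functorial
triangles $GY\to Y\to LY$ with $GY\in\T'$ and $\Hom(\T',LY)=0$. Both $G$ and $L$
commute with direct sums \cite{Nee}. We say that $L$ is the localization killing $\T'$.

A finite set $\Sigma$ of objects is \emph{simple-minded} if
$\Hom(S,T[k])=0$ for $k<0$ and $\Hom(S,T)=\Bbbk^{\delta_{ST}}$, for all $S,T\in\Sigma$.
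Suppose that $\Sigma$ consists of compact generators of $\T$. Then the subcategory
$\T^c$ of compact objects has a bounded $t$-structure, whose heart has finite
length and has $\Sigma$ as its set of simple objects. In particular, \emph{every
compact object is built from $\Sigma$ by shifts and cones alone}
\cite[Proposition 5.4]{KY}, \cite[Theorem 4.4]{Sch}.

For $Y\in\T$, write $Y\ge d$ if $\Hom(S,Y[k])=0$ for all $S\in\Sigma$ and $k<d$. For
balanced complexes and $\Sigma=\{V_l\}$ this is the earlier notion. We often use
that the cone of a map $X\to Y$ is $\ge d$ when $X\geq d+1$ and $Y\geq d$.

\begin{lemma}\label{lemma-sm}
Let $\Sigma'\subset\Sigma$ generate the localizing subcategory $\T'$.
\begin{enumerate}
\item[(i)] Let $h$ be a homological functor on $\T$ commuting with direct sums. If
$h(S[k])=0$ for all $S\in\Sigma$ and $k\leq0$, then $h(Y)=0$ for all $Y\geq0$.
\item[(ii)] If $Y\in\T'$ is $\geq0$ with respect to $\Sigma'$, then $\Hom(S,Y[k])=0$ for
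$S\in\Sigma\setminus\Sigma'$ and $k\leq0$. In particular $Y\geq0$ with respect to $\Sigma$.
\item[(iii)] We have $Y\geq0$ if and only if $GY\geq0$ and $LY\geq0$. If
$S,T\in\Sigma\setminus\Sigma'$, then $GT\geq1$ and $\Hom(S,LT[k])=\Hom(S,T[k])$ for $k\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of $h(Y)$ comes from a map $X\to Y$ with $X$ compact
\cite[Section 2]{Kr}. If $Y\geq0$, this map factors through $\tau_{\geq0}X$, on which
$h$ vanishes. This proves (i). For (ii), apply (i) in $\T'$ to $\Hom(S,-)$. Part (iii)
follows from (ii) and the triangle $GY\to Y\to LY$.
\end{proof}

\section{Module categories}

We now turn to KLR algebras. The property of the differential that drives the
paper is Lemma \ref{lemma-mackey}: restriction twists only one of the two tensor
factors.

\subsection{The $p$-DG KLR algebra}

Let $\Gamma$ be a finite oriented graph without loops or multiple edges, with
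vertex set $I$. Put $i\cdot i=2$, put $i\cdot j=-1$ if $i,j$ are adjacent, and
$i\cdot j=0$ otherwise. For $\nu\in\N[I]$, the KLR algebra $R(\nu)$ is generated by
idempotents $1_{\mathbf i}$, one for each word $\mathbf i$ of weight $\nu$, together
with dots $x_k$ and crossings $\psi_k$. We use the conventions of \cite{KQ}. Thus
$(x_k\psi_k-\psi_kx_{k+1})1_{\mathbf i}=\delta_{i_k,i_{k+1}}1_{\mathbf i}$, and a double
crossing of adjacent colors is $\pm(x_k-x_{k+1})$. The differential
$\partial=\partial_1$ is given by
\begin{equation}\label{eq-d}
\partial(1_{\mathbf i})=0,\qquad \partial(x_k)=x_k^2,\qquad
\partial(\psi_k1_{\mathbf i})=\delta_{i_k,i_{k+1}}1_{\mathbf i}-(i_k\cdot i_{k+1})\,x_k\psi_k1_{\mathbf i}.
\end{equation}
The differential $\partial_{-1}$ is conjugate to it by an automorphism, so we do
not mention it again.

Let $\sigma$ be the anti-automorphism that rotates a diagram by a half turn and
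changes the sign of each crossing of equal colors. It commutes with $\partial$,
because for equal colors $\partial\psi_k=-x_k\psi_k-\psi_kx_{k+1}$.

Following \cite{EQ4}, let $z$ be the derivation with $zx_k=-1$ that kills the other
generators. Then $[\partial,z]$ is the degree operator. Call a finitely generated
$p$-DG module \emph{admissible} if it has a compatible operator $z$ with the same
property. By Lemma \ref{lemma-z}, the tensor product over $R(\nu)$ of admissible
right and left modules is balanced.

The algebra $R(mi)$ is the nilHecke algebra $\mathrm{END}_{\Sym_m}(\Bbbk[x_1,\dots,x_m])$.
A direct check of \eqref{eq-d} shows that its polynomial representation is a
$p$-DG module when written as
\[
E_i^{(m)}(c)=\OO_1(c+m-1)\ot\cdots\ot\OO_1(c+1)\ot\OO_1(c).
\]
Let $\w{i^m(c)}$ be the right module obtained from it by $\sigma$. We omit $(c)$ when
$c=0$. The longest divided difference operator identifies $\w{i^m(c)}$ with the
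dual of $E_i^{(m)}(-c)$.

Write $\circ$, or juxtaposition, for the induction product. A \emph{monomial} is a
module $E_{i_1}^{(d_1)}\cdots E_{i_s}^{(d_s)}$. If twists $(c_k)$ are allowed, we speak
of a \emph{twisted monomial}. Products of right modules are written
$\w{i_1^{d_1}(c_1)\cdots i_s^{d_s}(c_s)}$. All these modules are admissible, and
projective over $R(\nu)$.

\begin{lemma}\label{lemma-mackey}
The restriction of $E_{i_1}^{(d_1)}(c_1)\cdots E_{i_s}^{(d_s)}(c_s)$ to
$R(\mu)\ot R(\mu')$ has a filtration by $p$-DG submodules. It has one subquotient
for each decomposition $d_k=a_k+b_k$ with $\sum a_ki_k=\mu$, namely
\[
\prod_k E_{i_k}^{(a_k)}(c_k+t_k)\ \boxtimes\ \prod_k E_{i_k}^{(b_k)}(c_k),
\qquad t_k=b_k+\sum_{l<k}(i_k\cdot i_l)b_l .
\]
For $\w{i_1^{d_1}(c_1)\cdots i_s^{d_s}(c_s)}$ the subquotients are
\[
\w{\cdots i_k^{a_k}(c_k)\cdots}\ \boxtimes\ \w{\cdots i_k^{b_k}(c_k+t'_k)\cdots},
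\qquad t'_k=a_k+\sum_{l>k}(i_k\cdot i_l)a_l .
\]
\end{lemma}

\begin{proof}
By definition, $E_i^{(a+b)}(c)$ restricts to $E_i^{(a)}(c+b)\boxtimes E_i^{(b)}(c)$. Now use
the Mackey filtration \cite[Proposition 2.18]{KL1}. Its subquotients are generated
by the diagrams $\psi_w$ in which, for all $l<k$, the $a_k$ strands pass to the left
across the $b_l$ strands. By \eqref{eq-d}, modulo diagrams with fewer crossings,
each such crossing contributes to $\partial\psi_w$ a dot on the strand moving left,
with coefficient $-i_k\cdot i_l$. It also contributes $-i_k\cdot i_l$ to the degree. So
the filtration is $\partial$-stable and has the stated twists. Apply $\sigma$ to get
the second statement.
\end{proof}

The functor $-\ot_{R(mi)}E_i^{(m)}$ is an equivalence from right $p$-DG $R(mi)$-modules
to $p$-DG $\Sym_m$-modules. It takes $\w{i^a(c)\,i^b(c')}$ to $\OO_a(c+b)\ot\OO_b(c')$.
Thus \eqref{eq-W} and its dual give
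\begin{equation}\label{eq-EE}
\w{i^a(c)\,i^b(c)}\cong W_{a,b}\ot\w{i^{a+b}(c)},\qquad
E_i^{(a)}E_i^{(b)}\cong W_{a,b}^*\ot E_i^{(a+b)} .
\end{equation}

\subsection{Restriction functors}

We work inside the homotopy category of $p$-DG $R(\nu)$-modules. Finitely generated
modules are compact there, and short exact sequences that split over $R(\nu)$ give
triangles \cite[Lemma 4.3]{Q1}.

\begin{defn}
Let $\T_\nu$ be the localizing subcategory generated by the modules $V_l\ot P$, with
$P$ a monomial of weight $\nu$. For $n\geq1$, let $\T_\nu^{i,n}$ be generated by those for
which $P$ begins with $E_i^{(m)}$ for some $m\ge n$. Write $G_{i,n}\to\mathrm{Id}\to L_{i,n}$
for the associated triangle of functors. We omit $n$ when $n=1$, and often omit $\nu$.
\end{defn}

These categories and functors are compatible with tensoring by balanced
complexes. Every object of $\T_\nu$ is isomorphic to one that is projective over
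$R(\nu)$, and we always use such representatives.

For a right $p$-DG $R(\mu)$-module $M$, set
\[
F_M(Y)=M\ot_{R(\mu)}\Res_{\mu,\nu-\mu}Y .
\]
We have $F_{M\circ M'}=F_{M'}F_M$. For $Y\in\T_\nu$, a short exact sequence in the
variable $M$ gives a triangle. By Lemma \ref{lemma-mackey}, $F_M$ takes a monomial
to an iterated extension of modules $(M\ot_{R(\mu)}Q)\ot P$, where $Q$ is a twisted
monomial and $P$ is a monomial. So $F_M$ maps $\T_\nu$ to $\T_{\nu-\mu}$ when $M$ is
admissible.

Write $F_i^{(m)}(c)$ for the functor attached to $\w{i^m(c)}$. Then $F_i^{(m)}$ is right
adjoint to $E_i^{(m)}\circ-$. The two functors we use most are
\[
C_{i,n}=L_iF_i^{(n)},\qquad \Theta_i=L_iF_i(-1).
\]

\begin{lemma}\label{lemma-basic}
\begin{enumerate}
\item[(i)] $F_i^{(m)}(c)$ maps $\T^{i,m+1}$ to $\T^i$, and maps $\T^j$ to $\T^j$ for $j\neq i$.
\item[(ii)] $\Theta_i$ vanishes on $\T^i$.
\item[(iii)] $C_{i,n}\cong F_i^{(n)}L_{i,n+1}\cong C_{i,n}G_{i,n}$, and
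$C_{i,n}(E_i^{(n)}\circ Y)\cong\Sym_n\ot L_iY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lemma-mackey}. For (ii), apply that lemma to
$E_i^{(n)}\circ P$. Every subquotient lies in $\T^i$, except possibly for
$\OO_1(-1)\ot P$ when $n=1$, and this one is contractible.

By adjunction and \eqref{eq-EE}, $F_i^{(n)}$ maps the right orthogonal of $\T^{i,n+1}$
into that of $\T^i$, and it kills the right orthogonal of $\T^{i,n}$. With (i), this
gives the first two isomorphisms of (iii). Finally, the natural map
$\Sym_n\ot Y\to F_i^{(n)}(E_i^{(n)}\circ Y)$ has cone in $\T^i$ for monomials $Y$, by
Lemma \ref{lemma-mackey}, and hence for all $Y$.
\end{proof}

\subsection{Compact modules}

\begin{prop}\label{prop-adj}
Let $X\in\T_\nu$ be compact.
\begin{enumerate}
\item[(i)] $G_{i,n}X$ is compact for all $n\geq1$.
\item[(ii)] If $\ell>0$ is divisible by $p$, there is a triangle of compact objects
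$X'\to X\to X''$ with $X''\in\T^{i,\ell}$ and $\Hom(X',\T^{i,\ell})=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with an observation used in both parts. Let $\mu+\mu'=\nu$. In the homotopy
category of $R(\mu)\ot R(\mu')$, let $\mc E$ be the localizing subcategory generated by
the $V_l\ot P\boxtimes P'$, with $P,P'$ monomials. Induction $\mathsf I:\mc E\to\T_\nu$ has a
right adjoint $\mathsf R$ commuting with direct sums, namely restriction followed by
projection to $\mc E$. Let $\mc E'\subset\mc E$ and $\T'\subset\T_\nu$ be localizing
subcategories generated by compact objects, and let $L'$ kill $\T'$. Assume:
\begin{enumerate}
\item[(a)] $\mathsf R$ and $L'$ preserve compact objects;
\item[(b)] $\mathsf I\mc E'\subset\T'$, $\mathsf R\T'\subset\mc E'$, and the cone of the unit
$\mathrm{Id}\to\mathsf{RI}$ takes values in $\mc E'$.
\end{enumerate}
Then $Y=L'\,\mathrm{Cone}(\mathsf{IR}X\to X)$ is compact. By (b), $\mathsf RY$ lies both in $\mc E'$
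and in its right orthogonal, so it is zero. Hence $Y$ is the image of $X$ under the
localization killing $\T'$ and $\mathsf I\mc E$. That localization therefore preserves
compact objects.

(i) Use descending induction on $n$. Take $\mu=ni$ and $\T'=\T^{i,n+1}$, and let $\mc E'$ be
generated by $E_i^{(n)}\boxtimes\T^i$. By Lemma \ref{lemma-mackey}, conditions (a) and (b)
follow from this claim: for a twisted monomial $Q$ of weight $ni$, there are a
compact $Q'\in\T_{ni}$ and a map $Q'\to Q$ inducing a quasi-isomorphism on
$\HOM(E_i^{(n)},-)$. Indeed, the projection of $Q\boxtimes P$ to $\mc E$ is then $Q'\boxtimes P$.

By \eqref{eq-V} and \eqref{eq-sym}, the generators $V_l\ot E_i^{(n)}$ of $\T_{ni}$ are
orthogonal in all degrees, and each has the polynomial ring $Z_n$ as its graded
endomorphism ring. The balanced complex $\HOM(E_i^{(n)},Q)$ is a finite module over
$\Bbbk[e_1^p,\dots,e_n^p]$, which commutes with $\partial$. Hence
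$\bigoplus_k\Hom(V_l\ot E_i^{(n)},Q[k])$ is a finite $Z_n$-module. Choose a map to $Q$ from a
finite sum of shifted generators which is surjective on these modules. Passing to
its fiber lowers their projective dimension, unless they are already free. The
claim follows by induction on that dimension.

(ii) The functor $\HOM(-,R(\nu))$, twisted by $\sigma$, is a duality of $\T^c_\nu$ that
reverses monomials. So it suffices to prove the analogue of (i) for the subcategory
$\T_\ell^{\mathrm{end}}$ defined by monomials \emph{ending} in $E_i^{(m)}$ with $m\geq\ell$. Use
descending induction on $\ell/p$. Take $\mu'=\ell i$ and $\T'=\T^{\mathrm{end}}_{\ell+p}$, and let
$\mc E'$ be generated by $\T_p^{\mathrm{end}}\boxtimes E_i^{(\ell)}$. By \eqref{eq-EE} and
Lemma \ref{lemma-W}(ii), $\mathsf I\mc E$ generates $\T^{\mathrm{end}}_\ell$.

Consider a subquotient $Q\boxtimes P$ of the restriction of a monomial. By
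\eqref{eq-EE} and Lemma \ref{lemma-W}(iii), $P$ is contractible unless all the $b_k$ are
divisible by $p$. In that case all the twists $t_k$ are divisible by $p$, so $Q$ is a
monomial shifted by a multiple of $p$. This gives (a). Since only multiples of $p$
strands are split off, it also gives (b).
\end{proof}

\section{The $t$-structure}

This section contains the main construction. We state it first, then prove
estimates for one and for two vertices, and finally assemble them.

\subsection{Simple objects}

\begin{thm}\label{thm-t}
Each $\T_\nu$ has a simple-minded set $\Sigma_\nu$ of compact generators, with
$\Sigma_0=\{V_l\}$, such that the following hold for all $i\in I$ and $Y\in\T_\nu$.
\begin{enumerate}
\item[(A)] $\T^i_\nu$ is generated by a subset $\Sigma^i_\nu\subset\Sigma_\nu$, whose members are
built by shifts and cones from objects $E_i^{(n)}\circ S'$ with $n\geq1$ and
$S'\in\Sigma_{\nu-ni}$. We have $G_iY\geq0$ if and only if $C_{i,n}Y\geq0$ for all $n\geq1$.
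\item[(B)] If $Y\geq0$, then $\Theta_iY\geq1$.
\end{enumerate}
\end{thm}

For $\nu\neq0$ the categories $\T^i_\nu$ generate $\T_\nu$, so $\Sigma_\nu=\bigcup_i\Sigma^i_\nu$. By
induction, (A) then shows that $W\ot Y\geq d+d'$ whenever $W\geq d$ and $Y\geq d'$.

\begin{eg}
Let $\Gamma$ be a triangle and $\nu=i+j+k$. By Lemma \ref{lemma-mackey},
\[
\HOM(E_iE_jE_k,E_jE_kE_i)=\OO_1(-2)\ot\OO_1\ot\OO_1\simeq\Bbbk[-1],
\]
and similarly after permuting the vertices. All other morphism complexes between
distinct monomials have a tensor factor $\OO_1(-1)$. So $\Sigma_\nu$ consists of the six
monomials tensored with the $V_l$. Their extensions form oriented cycles, so no
ordering makes them an exceptional collection.
\end{eg}

For the rest of this section we fix $\nu\neq0$ and \emph{assume the theorem in all
weights $\nu'<\nu$}.

\subsection{One vertex}

The next lemma promotes (B) to all divided powers and all twists.

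\begin{lemma}\label{lemma-one}
Let $\nu'\leq\nu$ and $Y\in\T_{\nu'}$. Suppose that $\Theta_iY\geq1$ and that $C_{i,n}Y\geq0$ for
all $n\geq1$. Then
\[
L_iF_i^{(m)}(c)Y\geq-m\lfloor c/p\rfloor\qquad(m\geq1,\ c\in\Z).
\]
In particular, this holds if $\nu'<\nu$ and $Y\geq0$.
\end{lemma}

\begin{proof}
By \eqref{eq-O} we may assume $0\le c<p$. For a coherent sheaf $\mc F$ on $\PP^m$,
Beilinson's spectral sequence \cite{Be} has terms
$E_1^{-k,s}=H^s(\mc F(-k))\ot\Omega^k(k)$, for $0\le k\le m$, and converges to $\mc F$. It is
equivariant if $\mc F$ is.

First take for $\mc F$ the pushforward of $\OO(r)\boxtimes\OO(-1)$ from $\PP^{m-r}\times\PP^r$
(such bundles appear in \cite{ES}). By the K\"unneth formula, $\mc F(-k)$ has no
cohomology for $0\le k\le m$ with $k\neq r$. For $k=r$ it has a single class, in degree $r$.
So $\mc F\cong\Omega^r(r)$, and this bundle corresponds to the right module
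$M_r=\w{i^{m-r}\,i^r(-1)}$.

Next take $\mc F=\OO(c)$. We obtain a resolution
\[
\cdots\lra W_{m,c-r}\ot M_r\lra\cdots\lra W_{m,c}\ot M_0\lra\w{i^m(c)}\lra0,
\]
in which $r\le\min(c,m)<p$. Here $W_{m,c-r}\geq0$ by Lemma \ref{lemma-W}(i). It remains to
show that $L_iF_{M_r}Y\geq r$. By \eqref{eq-EE} and Lemma \ref{lemma-basic}(ii), the object
$W^!_r\ot L_iF_{M_r}Y$ is $\Theta_i^rC_{i,m-r}Y$ if $r<m$, and is $\Theta_i^mY$ if $r=m$. Both are
$\geq r$, by the hypotheses and (B) in smaller weights. By Lemma \ref{lemma-W}(i), we can
remove the factor $W^!_r$ by tensoring with its dual and passing to a summand.
\end{proof}

\subsection{Two vertices}

Fix distinct vertices $i,j$. Let $L_{ij}$ be the localization killing $\T^i$ and $\T^j$.
Modules in this subsection are right $p$-DG modules whose weights are supported on
$\{i,j\}$. Put
\[
\Psi_M=L_{ij}F_M .
\]
We say that $M$ has \emph{order $\geq d$} if $\Psi_MY\geq d$ for every $Y\geq0$ of weight
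$\nu'<\nu$.

Let $M^{\geq a}\subset M$ be the submodule generated by the word spaces $M1_{\mathbf i}$ for
which $\mathbf i$ begins with $i^a$. It is stable under $\partial$, and under $z$ if $M$ is
admissible. We call $M^{\geq a}/M^{\geq a+1}$ the $a$-th \emph{$i$-layer}, and write
$\overline M=M/M^{\geq1}$. Call $N$ \emph{$i$-reduced} if $N=\overline N$.

If $N$ is $i$-reduced, then $\Psi_N$ vanishes on $\T^i$. Indeed, when a monomial begins
with $i$, so does one of the two factors of each subquotient in
Lemma \ref{lemma-mackey}. Therefore
\begin{equation}\label{eq-factor}
\Psi_{\w{i^a(c)}\circ N}\cong\Psi_N\,L_iF_i^{(a)}(c)\qquad\text{for $i$-reduced $N$}.
\end{equation}

\paragraph{Standard modules.} Suppose that $i$ and $j$ are adjacent. We use the
theory of standard modules in type $A_2$, which holds over any field
\cite[Section 3]{BKM}, \cite{KLo}. It concerns the underlying graded modules, and
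gives the following facts.
\begin{itemize}
\item The nonzero $i$-reduced modules have weights $bi+(b+u)j$ with $b,u\geq0$. In such
a weight the standard module is $\overline{\w{j^{b+u}i^b}}$. Its words are the shuffles
of $b$ copies of $ji$ and $u$ copies of $j$.
\item Its endomorphism ring is $\Sym_b\ot\Sym_u$. This is the quotient of the center
$\Sym_{b+u}\ot\Sym_b$ in which the $b$ variables of color $i$ are identified with $b$ of the
variables of color $j$. The functor $\omega(N)=N\ot_R E_j^{(b+u)}E_i^{(b)}$ is an equivalence
from $i$-reduced modules to $\Sym_b\ot\Sym_u$-modules.
\item The $a$-th $i$-layer of a finitely generated projective module is a direct sum of
shifts of $\w{i^a}\circ\overline{\w{j^{b+u}i^b}}$.
\end{itemize}

The equivalence $\omega$ is given by a $p$-DG bimodule, so it also applies to $p$-DG
modules. By the third fact, the $a$-th layer of a projective $M$ is induced from its
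restriction to $R(ai)\ot R(\mu-ai)$, via the counit of adjunction. That restriction is
obtained from $\Res\,M$ by applying the bar to the second factor. So \emph{the $a$-th
layer is filtered by the modules $M'\circ\overline{M''}$, where $M'\boxtimes M''$ runs through
the subquotients in Lemma \ref{lemma-mackey} with $M'$ of weight $ai$}. In every case
below, at most one of these is nonzero.

\begin{lemma}\label{lemma-omega}
Let $M=\w{j^s(c)\,i^b(c')\,j^t}$. If $s<b$, then $\overline M=0$. If $s\geq b$, then
\[
\omega(\overline M)\cong\OO_b(c+c')\ot\big(\OO_{s-b}(c+t)\ot\OO_t\big)
\]
as $p$-DG modules over $\Sym_b\ot\Sym_{s-b+t}$.
\end{lemma}

\begin{proof}
The description of the words of a standard module shows that $\overline M\neq0$ exactly
when $s\geq b$. By Lemma \ref{lemma-mackey},
\[
M\ot_RE_j^{(s+t)}E_i^{(b)}\cong\OO_s(c+t)\ot\OO_t\ot\OO_b(c'-t).
\]
Now $\overline M$ is a quotient of $\overline{\w{j^s(c)\,i^b(c')}}\circ\w{j^t}$. So the map to
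$\omega(\overline M)$ factors through the quotient in which the last $b$ variables are
identified with $b$ of the first $s$. That quotient is the module in the statement. It is
free of rank one over a domain that is finite over $\Sym_b\ot\Sym_{s-b+t}$, so its
proper quotients are torsion. But $\omega(\overline M)$ is free and nonzero.
\end{proof}

For $b,u,r\geq0$, define
\[
D^i_{b,u}(-r)=\overline{\w{j^{b+u}(-r)\,i^b(r)}},\qquad D^i_{b,u}=D^i_{b,u}(0).
\]
Then $\omega(D^i_{b,u}(-r))=\OO_b\ot\OO_u(-r)$. The $i$-layers of $\w{j^{b+u}(-r)\,i^b(r)}$ are
\begin{equation}\label{eq-layers}
\w{i^a(r)}\circ D^i_{b-a,u+a}(-r-a),\qquad 0\leq a\leq b .
\end{equation}

\begin{lemma}\label{lemma-orders}
\begin{enumerate}
\item[(i)] $D^i_{b,u}(-r)$ has order $\geq u\lceil r/p\rceil$.
\item[(ii)] If $k\geq r\geq1$, the $i$-reduced module $N$ with
$\omega(N)=\OO_b\ot(\OO_r(-k)\ot\OO_t)$ has order $\geq1$.
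\item[(iii)] For $b=1$, the $i$-reduced module $N$ with $\omega(N)=\OO_1(-1)\ot\OO_u$ has
order $\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use induction on $b$. The module $\w{i^b(r)}$ is $j$-reduced. So by \eqref{eq-factor}
and Lemma \ref{lemma-one}, the module $\w{j^{b+u}(-r)\,i^b(r)}$ has order
\[
\geq(b+u)\lceil r/p\rceil-b\lfloor r/p\rfloor\geq u\lceil r/p\rceil .
\]
For $a\geq1$, its layer \eqref{eq-layers} has order
\[
\geq-a\lfloor r/p\rfloor+(u+a)\lceil (r+a)/p\rceil\geq u\lceil r/p\rceil+1 .
\]
The quotient by these layers thus has the stated order.

(ii) Put $u=r+t$. Embed $\PP^r\times\PP^t$ in $\PP^r\times\PP^u$ as the set of pairs of divisors
$\Delta\leq\Delta'$. It is the zero scheme of a regular section of $\mc V\boxtimes\OO(1)$, where
$\mc V$ is the rank $r$ bundle with fibers $H^0(\OO_\Delta(u))$. Twist the Koszul complex by
$\OO(-k)$ on $\PP^r$ and take sections over $\mathbb A^r\times\mathbb A^u$. Through $\omega$, this
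gives a resolution of $N$ whose $l$-th term is
\[
K_l\ot D^i_{b,u}(-l),\qquad K_l=H^0(\mathbb A^r,\Lambda^l\mc V^*\ot\OO(-k)),\qquad 0\leq l\leq r .
\]
Over $\mathbb A^r$, the bundle $\mc V$ has a basis in degrees $-u,-u+2,\dots,-u+2r-2$. Hence
$K_l$ lives in degrees at least $rk+l(u-2r+2)\geq r^2+l(2-r)>0$. By Lemma \ref{lemma-z},
$K_l\geq1$. By (i), the $l$-th term has order $\geq1+u\lceil l/p\rceil\geq1+l$, as required.

(iii) By Lemma \ref{lemma-omega}, $N$ is the zeroth layer of $\w{j^{u+1}\,i(-1)}$. The only
other layer is $\w{i(-1)\,j^{u+1}(-1)}$. By \eqref{eq-factor} and Lemma \ref{lemma-one}, these
two twisted monomials have orders $\geq1$ and $\geq2$, respectively.
\end{proof}

\paragraph{Test modules.} A \emph{test module} is one of the modules $\w{i^sj^mi^t}$ or
$\w{j^si^mj^t}$ with $m\geq s+t$ and $m\geq1$. These lift the canonical basis of type $A_2$,
and the family is symmetric in $i$ and $j$.

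If $i$ and $j$ are not adjacent, we define $D^i_{b,u}$ only for $b=0$, by $D^i_{0,u}=\w{j^u}$.
The test modules are then the $\w{i^aj^u}\cong\w{j^ui^a}$ of nonzero weight. From here on
both cases are allowed.

\begin{lemma}\label{lemma-test}
The first nonzero $i$-layer of a test module has the form $\w{i^a}\circ D^i_{b,u}$. Each later
layer has the form $\w{i^{a'}}\circ N$, where $a'>a$ and $N$ is $i$-reduced of order $\geq1$.
Every triple $(a,b,u)\neq(0,0,0)$ arises from some test module.
\end{lemma}

\begin{proof}
In the nonadjacent case there is a single layer. Assume that $i,j$ are adjacent.

The layers of $\w{i^sj^mi^t}$ are
$\w{i^{s+r}}\circ\big(W_{s,r}\ot D^i_{t-r,m-t+r}(-r)\big)$ for $0\le r\le t$. We have
$W_{s,r}\geq-sr/p$ by Lemma \ref{lemma-z}. So by Lemma \ref{lemma-orders}(i), the second factor
has order $\geq r(m-s-t+r)/p$. For $r\geq1$ this is positive, and hence the order is $\geq1$.
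For $r=0$ we obtain all triples with $u\geq a$.

By Lemma \ref{lemma-omega}, the layers of $\w{j^si^mj^t}$ are $\w{i^{m-s+r}}\circ N_r$ for
$0\leq r\leq s$, where
\[
\omega(N_r)=\OO_{s-r}\ot\big(\OO_r(-k)\ot\OO_t\big),\qquad k=m-s-t+r\geq r .
\]
Lemma \ref{lemma-orders}(ii) applies for $r\geq1$. For $r=0$ we obtain all triples with $a\geq u$.
\end{proof}

For $Y$ of weight at most $\nu$, consider the condition
\[
(*_i)\qquad C_{i,a}Y\geq0\ \text{ for all }a\geq1,\qquad
\Psi_{D^i_{b,u}}Y\geq0\ \text{ for all }(b,u)\neq(0,0).
\]
Let $(*_j)$ be the same condition with the roles of $i$ and $j$ exchanged.

\begin{prop}\label{prop-compare}
Let $Y\in\T_{\nu'}$.
\begin{enumerate}
\item[(i)] If $\nu'\leq\nu$, then $(*_i)$ and $(*_j)$ are equivalent.
\item[(ii)] If $\nu'<\nu$ and $\Psi_{D^i_{b,u}}Y\geq0$ for all $(b,u)$, including $(0,0)$, then
$L_iY\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
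We prove both parts by induction on $\nu'$. For (i), we show that $(*_i)$ holds if and only
if $\Psi_AY\geq0$ for all test modules $A$. The latter condition is symmetric in $i$ and $j$.

If $(*_i)$ holds, then by Lemma \ref{lemma-test} and \eqref{eq-factor} each layer of $A$
contributes an object $\geq0$ to $\Psi_AY$. Conversely, suppose that all $\Psi_AY$ are $\geq0$.
Use descending induction on $a$, so that $C_{i,a'}Y\geq0$ for $a'>a$. Choose $A$ with first
layer $\w{i^a}\circ D^i_{b,u}$. Its later layers contribute objects $\geq1$. Hence
$\Psi_{D^i_{b,u}}F_i^{(a)}Y\geq0$ whenever $(a,b,u)\neq(0,0,0)$. For $a\geq1$, part (ii) in a smaller
weight gives $C_{i,a}Y\geq0$. For $a=0$ we get the second half of $(*_i)$.

In (ii), the object $X=L_iY$ satisfies $(*_i)$, and hence $(*_j)$. So $G_jX\geq0$ by (A), while
$G_iX=0$. Also $L_{ij}X=\Psi_{D^i_{0,0}}Y\geq0$. Apply Lemma \ref{lemma-sm} with
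$\Sigma'=\Sigma^i_{\nu'}\cup\Sigma^j_{\nu'}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-t}}

\paragraph{Construction.} Fix $i$. By descending induction on $n\geq1$, we construct
simple-minded sets $\Sigma^{i,n}$ of compact generators of $\T_\nu^{i,n}$ such that
\begin{equation}\label{eq-crit}
Y\geq0\iff C_{i,m}Y\geq0\text{ for all }m\geq n\qquad(Y\in\T_\nu^{i,n}).
\end{equation}
For large $n$ the category is zero. Suppose that $\Sigma^{i,n+1}$ has been constructed. Let $\ell$
be the least multiple of $p$ greater than $n$. For each
$S'\in\Sigma_{\nu-ni}\setminus\Sigma^i_{\nu-ni}$, Proposition \ref{prop-adj}(ii) gives a triangle
\[
X'\lra E_i^{(n)}\circ S'\lra X'',\qquad X''\in\T^{i,\ell},\quad \Hom(X',\T^{i,\ell})=0 .
\]

Let $Y\in\T^{i,n+1}$ be $\geq0$. We claim that $\Hom(X',Y)=0$. We have
\[
\Hom(X',Y)=\Hom(E_i^{(n)}\circ S',L_{i,\ell}Y)=\Hom(S',Z),\qquad Z=F_i^{(n)}L_{i,\ell}Y\in\T^i .
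\]
By \eqref{eq-EE}, $C_{i,r}Z=W_{n,r}\ot C_{i,n+r}L_{i,\ell}Y$ for $r\geq1$. This vanishes if $n+r\geq\ell$.
Otherwise $r<p$, and it equals $W_{n,r}\ot C_{i,n+r}Y$, which is $\geq0$ by
Lemma \ref{lemma-W}(i). So $Z\geq0$ by (A), and the claim follows from Lemma \ref{lemma-sm}(ii).

By Proposition \ref{prop-adj}(i), $G_{i,n+1}X'$ is compact. Define
\[
S=\mathrm{Cone}\big(\tau_{\leq0}G_{i,n+1}X'\lra X'\big).
\]
Then $G_{i,n+1}S\geq1$, and $\Hom(S,Y)=0$ for all $Y$ as above. If $T$ is obtained in the same
way from $T'$, these two properties and Lemmas \ref{lemma-basic}(iii) and \ref{lemma-sm}(iii) give
\[
\Hom(S,T[k])=\Hom(S,L_{i,n+1}T[k])=\Hom(S',\Sym_n\ot L_iT'[k])=\Hom(S',T'[k])
\]
for $k\leq0$. So adjoining the objects $S$ to $\Sigma^{i,n+1}$ gives a simple-minded set
$\Sigma^{i,n}$. It generates $\T^{i,n}$, since $S\cong E_i^{(n)}\circ S'$ modulo $\T^{i,n+1}$. Finally,
$\Hom(S,L_{i,n+1}Y[k])=\Hom(S',C_{i,n}Y[k])$, so \eqref{eq-crit} follows from
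Lemma \ref{lemma-sm}(iii). Put $\Sigma_\nu^i=\Sigma^{i,1}$.

\paragraph{Compatibility.} For $Y\in\T_\nu$, write $Y\succeq0$ if $C_{i,n}Y\geq0$ for all $i$
and all $n\geq1$. By \eqref{eq-crit}, this means that $\Hom(S,Y[k])=0$ for all $k<0$ and
all $S\in\bigcup_i\Sigma^i_\nu$. We first prove two facts.
\begin{enumerate}
\item[($\alpha$)] If $Y\in\T^i$ is $\geq0$ with respect to $\Sigma_\nu^i$, then $Y\succeq0$.
\item[($\beta$)] If $Y\succeq0$, then $L_iY\succeq0$.
\end{enumerate}
Let $j\neq i$. In ($\alpha$), every $\Psi_{D^i_{b,u}}$ kills $Y$. So $(*_i)$ holds, and hence so does
$(*_j)$.

In ($\beta$), let $(b,u)\neq(0,0)$. Then $\Psi_{\w{j^{b+u}i^b}}Y=\Psi_{\w{i^b}}C_{j,b+u}Y\geq0$. The layers
\eqref{eq-layers} with $a\geq1$ contribute objects $\geq1$, by Lemma \ref{lemma-orders}(i). Hence
$\Psi_{D^i_{b,u}}L_iY=\Psi_{D^i_{b,u}}Y\geq0$. So $L_iY$ satisfies $(*_i)$, and hence $(*_j)$. As $j$ was
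arbitrary, both facts follow.

Now let $S\in\Sigma^i_\nu$ and $T\in\Sigma^j_\nu$. By ($\alpha$), $\Hom(S,T[k])=0$ for $k<0$. Let $f:S\to T$ be
nonzero, with cone $Z$. We show that $f$ is an isomorphism.

The object $G_iT$ is compact and $\geq0$, and $S$ is simple in the heart of $(\T^i)^c$. So
$S\to H^0(G_iT)$ is injective, and $G_iZ\geq0$. Also $L_iZ=L_iT\succeq0$ by ($\beta$). Thus
$Z\succeq0$. Applying ($\beta$) to the vertex $j$ gives $L_jS[1]=L_jZ\succeq0$. Therefore
$\Hom(S,L_jS)=0$, which means that $S\in\T^j$.

In the $t$-structure of $(\T^j)^c$, both $S$ and $Z$ are $\geq0$, so $H^0(S)\to T$ is injective. If
$H^0(S)$ were zero, then $S[1]\succeq0$ by ($\alpha$), and $\Hom(S,S)$ would vanish. As $T$ is simple,
$H^0(S)\cong T$, and $f$ has a section. Since $\Hom(S,S)=\Bbbk$, the map $f$ is an isomorphism.

Let $\Sigma_\nu$ be $\bigcup_i\Sigma_\nu^i$, with isomorphic objects identified. We have shown that it
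is a simple-minded set of generators, and (A) holds by construction.

\paragraph{Vanishing.} It remains to prove (B), which we do for the vertex $j$. By
Lemma \ref{lemma-sm}(i), it is enough to show that $\Theta_jS\geq1$ for $S\in\Sigma_\nu$. If
$S\in\Sigma_\nu^j$, then $\Theta_jS=0$. So assume $S\in\Sigma^i_\nu\setminus\Sigma_\nu^j$ for some $i\neq j$. Then
$C_{j,n}S\geq1$ for all $n\geq1$. Put $Z=F_j(-1)S$, so that $\Theta_jS=L_jZ$. By
Lemma \ref{lemma-mackey}, $Z$ is bounded below. Thus it suffices to prove that
\[
d\leq0\ \text{ and }\ L_jZ\geq d\quad\Longrightarrow\quad L_jZ\geq d+1 .
\]
By Proposition \ref{prop-compare}(ii), we need $\Psi_{D^j_{t,u}}Z\geq d+1$ for all $(t,u)$. For
$(t,u)=(0,0)$ this object is zero, because $Z\in\T^i$. If $i,j$ are not adjacent, then $t=0$,
and for $u\geq1$ the object is $L_{ij}\Theta_jC_{i,u}S\geq1$. So let $i,j$ be adjacent, and put
$m=t+u\geq1$.

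We first estimate $\Psi_{\w{i^mj^t}}Z=\Psi_{\w{j(-1)\,i^mj^t}}S$ using $i$-layers. By
Lemma \ref{lemma-omega} there are two, namely $\w{i^m}\circ N$ and $\w{i^{m-1}}\circ N'$, where
\[
\omega(N)=\OO_0\ot\big(\OO_1(-1-u)\ot\OO_t\big),\qquad \omega(N')=\OO_1(-1)\ot\OO_t .
\]
Both $N$ and $N'$ have order $\geq1$, by Lemma \ref{lemma-orders}(ii) and (iii). If $m=1$, the
second layer contributes $\Psi_{N'}S$, which is zero since $S\in\T^i$. In all other cases the
order is applied to $C_{i,m}S$ or $C_{i,m-1}S$, which are $\geq0$ and have weight less than $\nu$.
Hence
\begin{equation}\label{eq-first}
\Psi_{\w{i^mj^t}}Z\geq1 .
\end{equation}

Next we estimate $C_{j,r}Z$ for $r\geq1$. The module $\w{j(-1)\,j^r}$ corresponds to
$\OO_1(r-1)\ot\OO_r$. Multiplication by $\prod_{k=1}^{r+1}(x-x_k)$ gives an exact sequence of $p$-DG
$\Sym_{r+1}$-modules
\[
0\lra\OO_1(-2)\ot\OO_{r+1}(-1)\lra\OO_1(r-1)\ot\OO_{r+1}\lra\OO_1(r-1)\ot\OO_r\lra0 .
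\]
It yields a triangle
\[
\OO_1(-2)\ot L_jF_j^{(r+1)}(-1)S\lra\OO_1(r-1)\ot C_{j,r+1}S\lra C_{j,r}Z .
\]
Lemma \ref{lemma-one} applies to $S[d-1]$ and gives $L_jF_j^{(r+1)}(-1)S\geq r+d$. By \eqref{eq-O},
the first term is then $\geq r+d+1$, and the second is $\geq2-r$. So
$C_{j,r}Z\geq\min(r+d,2-r)$.

Finally, the $j$-layers of $\w{i^mj^t}$ are $\w{j^r}\circ D^j_{t-r,u+r}(-r)$ for $0\le r\le t$. For $r\geq1$
the second factor has order $\geq r$. So this layer contributes to $\Psi_{\w{i^mj^t}}Z$ an object
which is $\geq\min(2r+d,2)\geq d+2$. Together with \eqref{eq-first}, this gives
$\Psi_{D^j_{t,u}}Z\geq d+1$. Theorem \ref{thm-t} is proved. \hfill$\Box$

\section{Grothendieck groups}

We now compute the Grothendieck groups, first with divided powers and then
without them. The results of Section 4 are available in all weights.

\subsection{The categorification theorem}

Let $\f$ be Lusztig's $\Z[q^{\pm1}]$-form of the positive half of the quantum group of
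$\Gamma$, with scalars extended to $\Op$. It is generated by the divided powers
$\theta_i^{(n)}$. Let $u^+=u^+_{\Op}(\Gamma)$ be the subalgebra generated by the $\theta_i$
(compare \cite[Section 35.4]{Lu2}).

In the homotopy category, let $\mc U_\nu$ be the thick subcategory generated by all
grading shifts of monomials. Let $\mc S_\nu\subset\mc U_\nu$ be the thick subcategory generated by
the grading shifts of the modules $R(\nu)1_{\mathbf i}=E_{i_1}\cdots E_{i_n}$. By
\cite[Corollary 6.10 and Section 7.2]{Q1}, $\mc S_\nu$ is equivalent to
$\mc D^c(R(\nu),\partial)$, and $\circ$ corresponds to derived induction.

\begin{thm}\label{thm-main}
Let $\Gamma$ be any finite oriented graph without loops or multiple edges, and let
$\Bbbk$ be any field of characteristic $p>0$.
\begin{enumerate}
\item[(i)] There is an isomorphism of $\Op$-algebras $\bigoplus_\nu K_0(\mc U_\nu)\cong\f$ taking
$[E_i^{(n)}]$ to $\theta_i^{(n)}$.
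\item[(ii)] The inclusions $\mc S_\nu\subset\mc U_\nu$ induce an isomorphism of $\Op$-algebras
\[
\bigoplus_\nu K_0(R(\nu),\partial)\cong u^+_{\Op}(\Gamma).
\]
Moreover $\f=u^+\oplus\f^{\geq p}$, where $\f^{\geq p}=\sum_{i}\sum_{n\geq p}\theta_i^{(n)}\f$.
\end{enumerate}
\end{thm}

We record two consequences before giving the proof.

\begin{cor}
Each $K_0(R(\nu),\partial)$ is a free $\Op$-module, and
\[
\sum_\nu\mathrm{rank}\,K_0(R(\nu),\partial)\,e^\nu=
\prod_{\alpha>0}\left(\frac{1-e^{p\alpha}}{1-e^\alpha}\right)^{\mathrm{mult}\,\alpha}.
\]
The product runs over all positive roots, real and imaginary.
\end{cor}

\begin{proof}
The submodule $\f^{\geq p}$ is spanned by canonical basis elements
\cite[Theorem 14.3.2]{Lu2}. So $\f/\f^{\geq p}$ is free. Its ranks are the weight multiplicities
of the integrable module of highest weight $(p-1)\rho$. The Weyl--Kac character and
denominator formulas give the product.
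\end{proof}

\begin{cor}\label{cor-cell}
Every object of $\mc D^c(R(\nu),\partial)$ is isomorphic to a $p$-DG module with a finite
filtration whose subquotients are grading shifts of the modules $R(\nu)1_{\mathbf i}$.
\end{cor}

\begin{proof}
Such objects form a dense triangulated subcategory, and their classes span $K_0$.
By Thomason's theorem \cite[Theorem 2.1]{Th}, a strictly full dense triangulated
subcategory is determined by its image in $K_0$.
\end{proof}

\begin{rmk}\label{rmk-form}
One could also divide $u^+$ by the radical of Lusztig's bilinear form, specialized at
a root of unity. Outside finite type this quotient can be smaller. Let $\Gamma$ be a
triangle and $\nu=i+j+k$, so that $u^+_\nu=\f_\nu$ has rank six. Up to a scalar, the Gram
matrix is $(q^{\mathrm{length}(v^{-1}w)})_{v,w\in S_3}$. Its row sums are $(1+q)(1+q+q^2)$, which vanish
at a primitive cube root of unity. So it is the subalgebra $u^+$, and not this
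quotient, that the $p$-DG KLR algebras categorify.
\end{rmk}

\subsection{Proof of Theorem \ref{thm-main}}

We use the following standard fact twice. Let $\mc A$ and $\mc B$ be thick subcategories of
the homotopy category with $\Hom(\mc A,\mc B)=0$. Then the class $\mc A*\mc B$ of extensions is a
thick subcategory, and its Grothendieck group is $K_0(\mc A)\oplus K_0(\mc B)$.

\paragraph{Generators.} Morphism complexes between monomials are balanced. So
\eqref{eq-V} gives $\Hom(\T_\nu^c,\T_\nu^c\{1\})=0$. The two dimensional complex $V_1\{d\}$ is an
extension of $\Bbbk\{d-1\}$ by $\Bbbk\{d+1\}$ (it is contractible if $p=2$). Therefore
$\T_\nu^c*\T_\nu^c\{1\}$ contains all grading shifts of monomials, and equals $\mc U_\nu$. Put
\[
K=\bigoplus_\nu K_0(\mc U_\nu),\qquad K^i=\sum_{n\geq1}[E_i^{(n)}]K,\qquad
\f^i=\sum_{n\geq1}\theta_i^{(n)}\f .
\]
By Theorem \ref{thm-t}(A), $K_\nu=\sum_iK^i_\nu$ for $\nu\neq0$. Hence \emph{monomials span $K$ over $\Op$}.

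\paragraph{The map to $\f$.} Every simple $R(\nu)$-module $L$ admits a $p$-DG structure.
Indeed, for $\nu\neq0$ there are $i$, $n\geq1$ and a simple module $L'$ such that $L$ is the
quotient of $L(i^n)\circ L'$ by its largest submodule killed by the idempotent
$1_{ni,\nu-ni}$ \cite[Section 3.2]{KL1}. Here $L(i^n)=E_i^{(n)}\ot_{\Sym_n}\Bbbk$ is a $p$-DG module, and
so is $L'$ by induction. The submodule is $\partial$-stable because $\partial$ kills the idempotent.

By \cite{KL1,KL2}, the classes of the projective covers $P_L$ of the simple modules,
taken up to shift, form a basis of $\f$. Define
\[
\chi:K\lra\f,\qquad \chi[X]=\sum_L[\HOM(X,L)^*]\,[P_L].
\]
This is well defined, since $\HOM(-,L)$ is an exact functor to the stable category of
finite dimensional $p$-complexes. It sends a monomial to the corresponding product of
divided powers. So $\chi$ is a surjective algebra homomorphism.

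\paragraph{Weights supported on two vertices.} Let $\mu\neq0$ be supported on $\{i,j\}$. We
claim that $\T^c_\mu$ is built by shifts and cones from the objects
\begin{equation}\label{eq-string}
V_l\ot E_i^{(a)}E_j^{(b+u)}E_i^{(b)}
\end{equation}
of weight $\mu$, where $b=0$ if $i,j$ are not adjacent. By Theorem \ref{thm-t}(A), \eqref{eq-EE}
and induction on $\mu$, this holds for $(\T_\mu^i)^c$. So we may work in $\T^c_\mu/(\T_\mu^i)^c$, which
embeds fully faithfully in $L_i\T_\mu$ \cite{Nee}.

The functor $L_{ij}$ is zero in nonzero weights supported on $\{i,j\}$. So in
Proposition \ref{prop-compare}(ii), only the pair $(b,u)$ with $\mu=bi+(b+u)j$ imposes a
condition. If there is no such pair, then $L_i\T_\mu=0$. Otherwise, $\Psi_{D^i_{b,u}}$ detects the
nonzero objects of $L_i\T_\mu$. Put $P=E_j^{(b+u)}E_i^{(b)}$. By \eqref{eq-layers}, this functor agrees
with $\HOM(P,-)$ on $L_i\T_\mu$. Moreover,
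\[
\HOM(P,L_iP)\simeq\Psi_{D^i_{b,u}}P=\Sym_b\ot\Sym_u .
\]
Thus the $V_l\ot L_iP$ form a simple-minded set of compact generators of $L_i\T_\mu$, and
the claim follows.

The number of triples $(a,b,u)$ in \eqref{eq-string} is the rank of $\f_\mu$. A surjection from a
module with $N$ generators onto a free module of rank $N$ is bijective. So $\chi$ is
bijective in weight $\mu$. If $\Gamma$ has a single vertex, the same follows from \eqref{eq-EE}.

\paragraph{General weights.} Suppose that $\chi$ is bijective in weights less than $\nu$, and
fix $i\neq j$. By \cite[Theorem 14.3.2]{Lu2}, each $\f^i$ is spanned by canonical basis
elements. So $\f^i+\f^j$ and $\bar\f=\f/(\f^i+\f^j)$ are free. By the induction hypothesis,
$K^i_\nu+K^j_\nu$ is spanned by the products of a basis of $K_\mu$ with lifts of a basis of
$\bar\f_{\nu-\mu}$, where $\mu\neq0$ is supported on $\{i,j\}$.

The number of these products is the rank of $\f^i_\nu+\f^j_\nu$. This is because, over
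$\mathbb Q(q)$, the positive half is a free left module over the subalgebra generated by
$\theta_i$ and $\theta_j$. Hence $\chi$ maps $K^i_\nu+K^j_\nu$ bijectively onto $\f^i_\nu+\f^j_\nu$.

Each canonical basis element of weight $\nu$ lies in some $\f^i$. Send it to its preimage in
$K^i$. By the previous paragraph, this does not depend on the choice of $i$. We obtain a
section of $\chi$ whose image is $\sum_iK_\nu^i=K_\nu$. This proves (i).

\paragraph{Removing divided powers.} Let $\mc J_\nu\subset\mc U_\nu$ be the thick subcategory
generated by the grading shifts of the monomials $E_i^{(n)}\circ P$ with $i\in I$ and $n\geq p$. By the
second half of Lemma \ref{lemma-mackey}, the complex $\HOM(R(\nu)1_{\mathbf i},E_i^{(n)}\circ P)$ is filtered by
complexes having $E_i^{(n)}$ as a tensor factor. For $n\geq p$, this has the tensor factor
$\OO_1(p-1)\simeq0$. Thus $\Hom(\mc S_\nu,\mc J_\nu)=0$.

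Next, by \eqref{eq-string} and \eqref{eq-EE}, each $E_jE_i^{(n)}$ is built by shifts and cones from
grading shifts of monomials $E_i^{(m)}E_{j_1}\cdots E_{j_r}$. By induction on $s$, the same holds for
$E_{k_1}\cdots E_{k_s}E_i^{(n)}$. If $m\geq p$, the monomial $E_i^{(m)}E_{j_1}\cdots E_{j_r}$ lies in $\mc J$, and its
class lies in $\f^{\geq p}$. If $m<p$, it lies in $\mc S$ by \eqref{eq-EE} and Lemma \ref{lemma-W}(i), and
its class lies in $u^+$ because $[m]!$ is a unit of $\Op$.

It follows that $\mc S*\mc J$ and $u^++\f^{\geq p}$ are stable under right multiplication by
divided powers. They contain the unit, so they equal $\mc U$ and $\f$. Therefore
\[
\f=K_0(\mc S)\oplus K_0(\mc J)=u^++\f^{\geq p},\qquad u^+\subset K_0(\mc S),\qquad
\f^{\geq p}\subset K_0(\mc J).
\]
Both inclusions must be equalities. This proves (ii). \hfill$\Box$

\begin{thebibliography}{BKM}

\bibitem[Be]{Be} A.~Beilinson, Coherent sheaves on $\PP^n$ and problems of linear algebra,
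\emph{Funct. Anal. Appl.} 12 (1978).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers,
\emph{Ast\'erisque} 100 (1982).

\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~McNamara, Homological properties of
finite-type Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163 (2014).

\bibitem[CF]{CF} L.~Crane and I.~Frenkel, Four-dimensional topological quantum field theory,
Hopf categories, and the canonical bases, \emph{J. Math. Phys.} 35 (1994).

\bibitem[ES]{ES} D.~Eisenbud and F.-O.~Schreyer, Betti numbers of graded modules and
cohomology of vector bundles, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem[EQ1]{EQ1} B.~Elias and Y.~Qi, An approach to categorification of some small quantum
groups II, arXiv:1302.5478.

\bibitem[EQ2]{EQ2} B.~Elias and Y.~Qi, A categorification of quantum $\mathfrak{sl}(2)$ at prime
roots of unity, arXiv:1503.05114.

\bibitem[EQ3]{EQ3} B.~Elias and Y.~Qi, Categorifying Hecke algebras at prime roots of unity,
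part I, arXiv:2005.03128.

\bibitem[EQ4]{EQ4} B.~Elias and Y.~Qi, Actions of $\mathfrak{sl}_2$ on algebras appearing in
categorification, arXiv:2103.00048.

\bibitem[Kas]{Kas} M.~Kashiwara, On crystal bases of the $q$-analogue of universal enveloping
algebras, \emph{Duke Math. J.} 63 (1991).

\bibitem[Kh]{Kh} M.~Khovanov, Hopfological algebra and categorification at a root of unity:
the first steps, \emph{J. Knot Theory Ramifications} 25 (2016).

\bibitem[KL1]{KL1} M.~Khovanov and A.~Lauda, A diagrammatic approach to categorification of
quantum groups I, \emph{Represent. Theory} 13 (2009).

\bibitem[KL2]{KL2} M.~Khovanov and A.~Lauda, A diagrammatic approach to categorification of
quantum groups II, \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[KQ]{KQ} M.~Khovanov and Y.~Qi, An approach to categorification of some small quantum
groups, \emph{Quantum Topol.} 6 (2015).

\bibitem[KLo]{KLo} A.~Kleshchev and J.~Loubert, Affine cellularity of
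Khovanov--Lauda--Rouquier algebras of finite types, arXiv:1310.4467.

\bibitem[KY]{KY} S.~Koenig and D.~Yang, Silting objects, simple-minded collections,
$t$-structures and co-$t$-structures for finite-dimensional algebras, \emph{Doc. Math.} 19 (2014).

\bibitem[Kr]{Kr} H.~Krause, Smashing subcategories and the telescope conjecture: an algebraic
approach, \emph{Invent. Math.} 139 (2000).

\bibitem[Lu1]{Lu1} G.~Lusztig, Canonical bases arising from quantized enveloping algebras,
\emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem[Lu2]{Lu2} G.~Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.

\bibitem[Nee]{Nee} A.~Neeman, The connection between the $K$-theory localization theorem of
Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 25 (1992).

\bibitem[Q1]{Q1} Y.~Qi, Hopfological algebra, \emph{Compos. Math.} 150 (2014).

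\bibitem[Q2]{Q2} Y.~Qi, A categorification of a quantum Frobenius map, arXiv:1607.02117.

\bibitem[Q3]{Q3} Y.~Qi, Stable cellularity in hopfological algebra, arXiv:2609.28295.

\bibitem[QS]{QS} Y.~Qi and J.~Sussan, $p$-DG cyclotomic nilHecke algebras II, arXiv:1811.04372.

\bibitem[Rou]{Rou} R.~Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.

\bibitem[Sch]{Sch} O.~Schn\"urer, Simple-minded subcategories and $t$-structures, preprint.

\bibitem[St]{St} A.~Stephens, Ph.D. thesis, University of Oregon.

\bibitem[Th]{Th} R.~Thomason, The classification of triangulated subcategories,
\emph{Compositio Math.} 105 (1997).

\end{thebibliography}

\end{document}
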